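\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\m}{\mathfrak m}
\newcommand{\bir}{\dashrightarrow}

\begin{document}

\title[Boundedness for K-semistable Fano varieties]{Boundedness for K-semistable Fano varieties in positive characteristic}
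\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study polarised klt pairs in positive characteristic whose volume and $\alpha$-invariant are bounded from below, such as K-semistable Fano varieties of volume at least $v$. In every dimension we prove effective birationality and, in the Fano case, boundedness of klt complements, with constants independent of the characteristic. Given log resolutions, only finitely many volumes occur. Given also log canonical models for klt pairs of general type, the varieties form a bounded family. For $3$-folds the finiteness of volumes is thus unconditional in all characteristics, and so is boundedness over $\Z[1/6]$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ground fields are algebraically closed, and have characteristic $p>0$ unless we say otherwise. Neither the field nor $p$ is fixed.

The log minimal model program (LMMP) can be run for log canonical $3$-folds when $p>5$ (\cite{HX}, \cite{Bir16}, \cite{BW}, \cite{Wal}). The next question is whether the varieties it produces lie in bounded families. In characteristic zero the answer rests on vanishing theorems, which fail in positive characteristic. Here we treat the following class in arbitrary dimension.

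\begin{defn}\label{def-P}
Let $n$ be a positive integer and $\alpha,v>0$. We write $\cP(n,\alpha,v)$ for the class of triples $(X,B,L)$, in all positive characteristics, such that:
\begin{itemize}
\item $(X,B)$ is a projective $n$-dimensional pair with $\Q$-boundary $B$.
\item $L$ is an ample $\Q$-Cartier integral divisor and $L-(K_X+B)$ is nef.
\item $L^n\geq v$, and $(X,B+\alpha D)$ is log canonical whenever $0\leq D\sim_\Q L$.
\end{itemize}
\end{defn}

Nothing is assumed about the Cartier index of $L$, the coefficients of $B$, or the $F$-singularities of $X$. We prove three theorems. The first is unconditional.

\begin{thm}[Birationality and complements]\label{thm-comp}
There are positive integers $m,N,c,\ell$, depending only on $n,\alpha,v$, such that every $(X,B,L)\in\cP(n,\alpha,v)$ satisfies:
\begin{enumerate}
\item $|K_X+mL|$ defines a birational map.
\item There is a $\Q$-divisor $\Delta\geq0$ such that $(X,\Delta)$ is $\frac1\ell$-lc, $N\Delta$ is integral and $N(K_X+\Delta)\sim cL$.
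\end{enumerate}
\end{thm}

The other two refer to the following standard statements, each understood over all algebraically closed fields of a given characteristic.
\begin{itemize}
\item[$(\mathrm R_n)$] If $Z$ is a projective variety of dimension $n$ and $Z_1\subsetneq Z$ is closed, there are a smooth projective variety $W$, a simple normal crossing (snc) divisor $\Sigma$ on $W$, and a morphism $W\to Z$ which restricts to an open immersion $W\setminus\Sigma\to Z\setminus Z_1$.
\item[$(\mathrm M_n)$] Every projective log smooth klt pair $(W,\Gamma)$ of dimension $n$, with $\Q$-boundary $\Gamma$ and $K_W+\Gamma$ big, has a log canonical model.
\end{itemize}
Both are true in characteristic zero (\cite{Hir}, \cite{BCHM}). Moreover $(\mathrm R_3)$ holds for all $p$ (\cite{CP}, \cite{Cut}) and $(\mathrm M_3)$ holds for $p\geq5$ (\cite{Bir16}, \cite{HW}). A class of projective varieties or pairs is \emph{bounded over $\Z$} if its members are geometric fibres of one projective family over a scheme of finite type over $\Z$.

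\begin{thm}[Finiteness of volumes]\label{thm-vol}
Let $(X,B,L)$ run through the members of $\cP(n,\alpha,v)$ in those characteristics where $(\mathrm R_n)$ holds. Then $L^n$ takes only finitely many values. Moreover each $X$ is the target of a birational contraction $W\bir X$, where the varieties $W$ are smooth and bounded over $\Z$.
\end{thm}

\begin{thm}[Boundedness]\label{thm-bdd}
Let $(X,B,L)$ run through the members of $\cP(n,\alpha,v)$ in those characteristics where $(\mathrm R_n)$ and $(\mathrm M_n)$ hold. Then there is a positive integer $M$, depending only on $n,\alpha,v$, such that $ML$ is a very ample Cartier divisor. In particular the varieties $X$ are bounded over $\Z$.
\end{thm}

For Fano varieties in characteristic zero, Theorem \ref{thm-bdd} is due to C.~Jiang \cite{Jia}, who used Birkar's work on complements \cite{Bir19}. Our substitute for vanishing theorems is the structure of the function field $K$ as a vector space over $K^q$, where $q=p^e$. The bounds on the volume and the $\alpha$-invariant force an Okounkov body of $L$ to contain a cube of definite size. This gives a basis of $K$ over $K^q$ consisting of sections of degree $O(q)$, and birationality follows. Next we expand sections of very large degree in a monomial basis of $K$ over $K^q$. The coefficients give sections of bounded degree whose vanishing is controlled along every divisor over $X$, and from these we build $\Delta$.

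Theorem \ref{thm-vol} does not use the LMMP in positive characteristic. Instead it depends on the following extension theorem. Log plurigenera can jump in families in positive characteristic (see for example \cite{Kol23}), but a fixed ample twist does not affect volumes.

\begin{thm}\label{thm-ext}
Let $\cW\to C$ be a smooth projective morphism with connected fibres of positive dimension to a smooth affine curve, and let $S$ be a closed fibre. Let $\Theta$ be a $\Q$-divisor with coefficients in $[0,1]$, whose components are pairwise disjoint and smooth over $C$. Put $D=K_{\cW}+S+\Theta$, let $r>0$ be an integer with $r\Theta$ integral, and put $V=H^0(S,rD|_S)$. Suppose that the base locus of $V$ contains no component of $\Theta|_S$. Then there is an ample divisor $A$ such that, for every $l\geq0$, the image of
$$H^0(\cW,lrD+A)\to H^0(S,(lrD+A)|_S)$$
contains $V^l\cdot H^0(S,A|_S)$.
\end{thm}

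Our main application is to K-semistable pairs, which we define by the valuative criterion (Definition \ref{def-K}).

\begin{cor}[K-semistable log Fano pairs]\label{cor-K}
Fix positive integers $n,r$ and a real number $v>0$. Let $(X,B)$ run through the K-semistable log Fano pairs of dimension $n$ with $rB$ integral and $(-K_X-B)^n\geq v$.
\begin{enumerate}
\item There are positive integers $m',N'$, depending only on $n$ and $v$, such that if $B=0$ then $|-m'K_X|$ is birational and $(X,\frac1{N'}G)$ is klt for some $G\in|-N'K_X|$.
\item In the characteristics where $(\mathrm R_n)$ holds, $(-K_X-B)^n$ takes only finitely many values in total.
\item In the characteristics where $(\mathrm R_n)$ and $(\mathrm M_n)$ hold, the varieties $X$ are bounded over $\Z$, and the Cartier index of $K_X+B$ is bounded.
\end{enumerate}
\end{cor}

\begin{cor}[$3$-folds]\label{cor-3}
The volumes of K-semistable Fano $3$-folds, taken over all positive characteristics, have no positive accumulation point. For each $v>0$, the K-semistable Fano $3$-folds of volume at least $v$ in characteristics $p\geq5$ are bounded over $\Z$.
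\end{cor}

We stress what is not proved. For $n\geq4$, Theorems \ref{thm-vol} and \ref{thm-bdd} are conditional, and so is Theorem \ref{thm-bdd} for $3$-folds with $p=2,3$. (A formalised proof of resolution in all characteristics is reported in \cite{JS}. We have not checked it and do not use it.) Nor do we obtain the Borisov--Alexeev--Borisov conjecture, because we do not bound the volume or the $\alpha$-invariant of an $\epsilon$-lc Fano variety from below. That conjecture was proved in characteristic zero by Birkar \cite{Bir21}, and recently for $3$-folds in sufficiently large characteristic by J.~Liu and X.~Jiang (see \cite{XJ}).

Several of our methods have precedents. The passage from Frobenius jets to adjoint linear systems is that of Musta\c t\u a and Schwede \cite{MS}. Lemma \ref{lem-uniform} is an elementary version of the uniform global generation of test ideals (\cite{Sch}, \cite{Mus}), with a Jacobian as test element as in \cite{HH}. The Cartier operator is also used to produce klt complements, in characteristic zero, in \cite{OAI}. Sections \ref{sec-models} and \ref{sec-bdd} follow the plan of Hacon, McKernan and Xu (\cite{HMX13}, \cite{HMX14}). The induction in Theorem \ref{thm-ext} is the one of Siu \cite{Siu}, P\u aun \cite{Pau} and Hacon--McKernan \cite{HM}, with the Cartier operator doing the work of the Ohsawa--Takegoshi theorem.

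After some preliminaries, Sections \ref{sec-bir} and \ref{sec-comp} prove the two parts of Theorem \ref{thm-comp}. Section \ref{sec-models} constructs bounded birational models and Section \ref{sec-ext} proves Theorem \ref{thm-ext}. Theorems \ref{thm-vol} and \ref{thm-bdd} and the corollaries are deduced in Section \ref{sec-bdd}.

\section{Preliminaries}

\subsection{Pairs and divisors}

We use the terminology of \cite{Kol13}. A \emph{pair} $(X,B)$ consists of a normal variety $X$ and a $\Q$-divisor $B\geq0$ with $K_X+B$ $\Q$-Cartier. Let $K=k(X)$. We fix a non-zero rational top form $\omega$, and put $K_Y=\dv_Y\omega$ on every normal birational model $Y$. For a $\Q$-divisor $D$ we regard
$$H^0(X,D)=\{g\in K^\times:\dv g+D\geq0\}\cup\{0\}$$
as a subspace of $K$. We also identify $g\in H^0(X,K_X+D)$ with the form $g\omega$.

If $D$ is $\Q$-Cartier and $E$ is a prime divisor over $X$, then $D(E)$ is the coefficient of $E$ in the pullback of $D$. The \emph{log discrepancy} of $E$ is
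$$a(E,X,B)=1+\ord_E\omega-(K_X+B)(E).$$
The pair is \emph{$\epsilon$-lc} if this is at least $\epsilon$ for every $E$. A \emph{birational contraction} is a birational map whose inverse contracts no divisor.

\begin{defn}\label{def-K}
A projective klt pair $(X,B)$ of dimension $n$ is \emph{log Fano} if $H=-(K_X+B)$ is ample. It is \emph{K-semistable} if
$$a(E,X,B)\geq\frac1{H^n}\int_0^\infty\vol(\pi^*H-tE)\,dt$$
for every prime divisor $E$ on every normal projective birational model $\pi:Y\to X$. A \emph{Fano variety} is a log Fano pair with $B=0$.
\end{defn}

\subsection{The Cartier operator}

Let $K/k$ be a function field of dimension $n$ and let $q=p^e$. If $z=(z_1,\dots,z_n)$ is a separating transcendence basis, the monomials $z^a$ with $a\in\{0,\dots,q-1\}^n$ form a basis of $K$ over $K^q$. Write $\mathbf 1=(1,\dots,1)$, $dz=dz_1\wedge\dots\wedge dz_n$ and $\frac{dz}z=z^{-\mathbf 1}dz$.

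\begin{prop}[{\cite[1.3]{BK}, \cite[Section 2]{Tan}}]\label{cartier}
There is an additive map $\Tr:\Omega^n_K\to\Omega^n_K$ whose iterates have the following properties.
\begin{enumerate}
\item $\Tr^e(g^q\theta)=g\Tr^e(\theta)$. For every separating transcendence basis $z$ and $a\in\Z^n$, the form $\Tr^e(z^a\frac{dz}z)$ equals $z^{a/q}\frac{dz}z$ if $a\in q\Z^n$, and is zero otherwise.
\item Let $Y$ be a normal model of $K$, $D$ an integral divisor and $\Theta$ a reduced divisor. Then $\Tr^e$ defines a map
$$F^e_*\OO_Y(K_Y+\Theta+qD)\to\OO_Y(K_Y+\Theta+D).$$
\item Where $Y$ is smooth and $\Theta$ is snc, this map is surjective and commutes with taking the residue along a component of $\Theta$.
\end{enumerate}
\end{prop}

Parts (2) and (3) follow from (1) in local coordinates, since (2) can be checked in codimension one. The form of (1) which we use most is
\begin{equation}\label{eq-coeff}
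\Tr^e\big(f\,z^{(q-1)\mathbf 1-a}\,dz\big)=g_a\,dz
\qquad\text{if}\quad f=\sum_{b\in\{0,\dots,q-1\}^n}g_b^q\,z^b .
\end{equation}

\subsection{Okounkov bodies}

Let $z_1,\dots,z_n$ be local coordinates at a smooth closed point $x$ of a projective variety $X$. Order monomials first by degree and then lexicographically. The exponent of the lowest term of a power series defines a valuation $\val:K^\times\to\Z^n$. For $f\in\OO_{X,x}$ the entries of $\val f$ add up to $\mult_xf$. Using a local trivialisation, we apply $\val$ to sections of the powers of a line bundle.

\begin{prop}[{\cite[Proposition 2.1]{LM}, \cite[Theorem 1.6]{KK}}]\label{okounkov}
Suppose $rL$ is a very ample Cartier divisor. For $t\in r\Z_{>0}$ let $\mathcal S_t\subset\Z^n$ be the set of values of non-zero sections of $tL$. Then the closure $\Omega$ of $\bigcup_t\frac1t\mathcal S_t$ is a convex body of volume $L^n/n!$. If $Q$ is a compact subset of the interior of $\Omega$, then $tQ\cap\Z^n\subset\mathcal S_t$ for all large $t\in r\Z$.
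\end{prop}

The cited results apply because $\mathcal S_t$ has $h^0(X,tL)$ elements and $\mathcal S_r$ contains $0$ and the standard basis vectors.

\subsection{Log smooth pairs}

Let $\Sigma$ be an snc divisor on a smooth variety $W$ of dimension $n$. Blow up the $n$-fold points of $\Sigma$, then the birational transform of the $(n-1)$-fold locus, and so on down to the double locus. We call the result $W^{(1)}$, with reduced total transform $\Sigma^{(1)}$, the \emph{barycentric blow-up}, and we write $(W^{(j)},\Sigma^{(j)})$ for its iterates. It is log smooth and crepant over $(W,\Sigma)$. The birational transforms of the components of $\Sigma$ are disjoint on $W^{(1)}$. The construction commutes with taking fibres in a log smooth family.

\begin{lem}\label{lem-bary}
Let $\ell$ be a positive integer. A prime divisor $E$ over $W$ with $a(E,W,(1-\frac1\ell)\Sigma)\leq1$ is a divisor on $W^{(\ell)}$.
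\end{lem}

\begin{proof}
We may assume that $E$ is exceptional over $W$. Then $a(E,W,0)\geq2$, so $\Sigma(E)>0$. The number $a(E,W,\Sigma)$ is a non-negative integer, and by assumption
$$a(E,W,\Sigma)+\tfrac1\ell\Sigma(E)\leq1 .$$
Therefore $a(E,W,\Sigma)=0$ and $\Sigma(E)\leq\ell$.

Suppose that $E$ is exceptional over $W^{(j)}$. As $a(E,W^{(j)},\Sigma^{(j)})=0$, its centre lies in $\Sing\Sigma^{(j)}$, so its centre on $W^{(j+1)}$ lies in an exceptional divisor of $W^{(j+1)}\to W^{(j)}$. Each such divisor has coefficient at least $2$ in the pullback of $\Sigma^{(j)}$. Hence $1\leq\Sigma^{(j+1)}(E)\leq\Sigma^{(j)}(E)-1$. This can happen at most $\ell-1$ times.
\end{proof}

\subsection{Families}

We will use Noetherian induction in the following form.

\begin{rem}\label{rem-noeth}
Let $T$ be a scheme of finite type over $\Z$ and let $\cT$ be a collection of geometric points of $T$. Suppose that we wish to divide $\cT$ into finitely many parts with some property. By Noetherian induction we may assume that $T$ is integral and that the image of $\cT$ is dense, and we may discard the points lying over a proper closed subset. The geometric generic point $\eta$ of $T$ then has characteristic zero, or the same characteristic as every point of $\cT$.

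Any finite collection of varieties, morphisms and divisors over $\eta$ spreads out over an integral scheme $T'$ which is finite and surjective over a dense open subset of $T$. The remaining points of $\cT$ lift to $T'$, so we may replace $T$ by $T'$. After shrinking $T$, the following properties pass from $\eta$ to all geometric fibres \cite[\S\S8, 9, 17]{EGA}: being integral, normal or log smooth; being birational or an open immersion; being very ample; and having a given dimension or degree.
\end{rem}

\section{Birationality}\label{sec-bir}

From here until the end of Subsection \ref{sub-hyp} we fix $(X,B,L)\in\cP(n,\alpha,v)$. A number is \emph{bounded} if it is bounded above in terms of $n,\alpha,v$. We write $a(E)=a(E,X,B)$, which is non-negative. For integers $i,l$ put
$$R_{i,l}=H^0(X,iK_X+lL).$$
For $0\neq g\in R_{i,l}$ and a prime divisor $E$ over $X$, put
$$\nu_E(g)=\ord_Eg+i(K_X+B)(E)+lL(E).$$
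The bidegree $(i,l)$ will always be clear from the context. Note that $\nu_E$ is additive on products.

\begin{lem}\label{lem-order}
Let $i,l\geq0$.
\begin{enumerate}
\item If $0\neq g\in R_{i,l}$ then $0\leq\nu_E(g)\leq\frac{i+l}{\alpha}a(E)$ for every $E$.
\item $\dim R_{0,l}\leq\binom{n+\lfloor ln/\alpha\rfloor}{n}$, and $L^n\leq(n/\alpha)^n$.
\end{enumerate}
\end{lem}

\begin{proof}
The $\Q$-Cartier divisor $D=\dv g+i(K_X+B)+lL$ is effective, and $D(E)=\nu_E(g)$. For rational $\delta>0$ the divisor $i(L-K_X-B)+\delta L$ is ample, so it is $\Q$-linearly equivalent to some $D'\geq0$. Then $D+D'\sim_\Q(i+l+\delta)L$, and Definition \ref{def-P} gives $\alpha D(E)\leq(i+l+\delta)a(E)$. Letting $\delta\to0$ proves (1).

The order of vanishing at a smooth closed point $x\notin\Supp B$ has log discrepancy $n$. By (1), a non-zero section of $lL$ has multiplicity at most $ln/\alpha$ at $x$. This gives (2).
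\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-comp}(1)]\

\textbf{Step 1}: A basis of $K$ over $K^q$.

Apply Proposition \ref{okounkov} at a smooth point $x\notin\Supp B$. The body $\Omega$ has volume at least $v/n!$. By the proof of Lemma \ref{lem-order}(2) it lies in the simplex $\{u\in\R_{\geq0}^n:\sum u_i\leq n/\alpha\}$. By John's ellipsoid theorem, the interior of $\Omega$ therefore contains a translate $Q$ of $[0,\rho]^n$, where $\rho>0$ depends only on $n,\alpha,v$.

For large $q=p^e$ choose a multiple $t$ of $r$ with $q/\rho\leq t\leq2(q-1)/\rho$. The cube $tQ$ contains a lattice point in each class of $\Z^n/q\Z^n$. So there are $q^n$ sections of $tL$ whose values are distinct modulo $q$. Non-zero elements of $K^q$ have values in $q\Z^n$, so these sections are linearly independent over $K^q$. Hence they form a basis of $K$ over $K^q$.

\textbf{Step 2}: Seshadri constants.

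These sections generate $F^e_*\OO_X(tL)$ over a dense smooth open subset $U$. Thus for each closed point $y\in U$, the space $H^0(X,tL)$ surjects onto $\OO_X(tL)\otimes\OO_X/\m_y^{[q]}$, and so onto $\OO_X(tL)\otimes\OO_X/\m_y^q$. Given a curve $C$ through $y$, take a section of multiplicity $q-1$ at $y$ whose initial form does not vanish on the tangent cone of $C$. This shows that
$$L\cdot C\geq\frac{q-1}t\mult_yC\geq\frac\rho2\mult_yC .$$

Fix an integer $m>8(n+1)/\rho$. Let $\pi:\tilde X\to X$ be the blow-up of two distinct closed points $y,y'\in U$, and let $G$ be the sum of their preimages. By the inequality above $\pi^*L-\frac\rho4G$ is nef. Also $\pi^*L-\delta G$ is ample for small $\delta>0$. It follows that $m\pi^*L-2(n+1)G$ is ample.

\textbf{Step 3}: Adjoint sections.

Let $I$ be the ideal of $\{y,y'\}$. By Serre vanishing on $\tilde X$, the space $H^0(X,tmL)$ surjects onto the sections modulo $I^{2(n+1)t}$ for all large and sufficiently divisible $t$. Take a new large power $q=p^e$, and such a $t$ with $q/2\leq t\leq3q/4$. Since $L$ is ample, $\OO_X(K_X+jL)$ is globally generated for all large $j$. So $K_X+(q-t)mL$ has a section vanishing at neither $y$ nor $y'$. Multiplying by it, we see that $H^0(X,K_X+qmL)$ surjects onto the sections modulo $I^{(n+1)q}$.

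We have $I^{(n+1)q}\subset(I^2)^{[q]}$. The map
$$\Tr^e:F^e_*\OO_X(K_X+qmL)\to\OO_X(K_X+mL)$$
is surjective over $U$, and sends multiples of $(I^2)^{[q]}$ to multiples of $I^2$. Therefore $H^0(X,K_X+mL)$ surjects onto the sections modulo $I^2$. So $|K_X+mL|$ separates points and tangent vectors on $U$, and defines a birational map.
\end{proof}

As $k$ is perfect and infinite, we can now choose non-zero sections
$$s_0,\dots,s_{n+1}\in R_{1,m}$$
such that the functions $x_i=s_i/s_0$, for $1\leq i\leq n+1$, generate $K$ over $k$, and $x=(x_1,\dots,x_n)$ is a separating transcendence basis. We keep this choice below.

\section{Complements}\label{sec-comp}

Put $\lambda=(n+2)(m+1)/\alpha$, and define $w\in K^\times$ by $s_0^{n+1}dx=w\omega$.

\begin{lem}\label{lem-jac}
We have $w\in R_{n+2,(n+1)m}$. For every prime divisor $E$ over $X$,
$$\nu_E(w)\leq\lambda a(E),\qquad n\,\nu_E(s_0)\leq\lambda a(E),\qquad a(E)\geq\frac1{1+\lambda}.$$
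\end{lem}

\begin{proof}
Given $E$, choose $i\in\{0,\dots,n\}$ with $\ord_Es_i$ minimal. We have
$$w\omega=\pm s_i^{n+1}\bigwedge_{0\leq j\leq n,\ j\neq i}d(s_j/s_i),$$
and each $s_j/s_i$ is regular along $E$. So $\ord_E(w\omega)\geq(n+1)\ord_Es_i$. Applied to the prime divisors of $X$, this shows that $w\in R_{n+2,(n+1)m}$. The first two inequalities now follow from Lemma \ref{lem-order}(1). For arbitrary $E$ the same estimate reads
$$\nu_E(w)\geq1-a(E)+(n+1)\nu_E(s_i)\geq1-a(E).$$
Together with the first inequality, this gives the third.
\end{proof}

The point of the next lemma is that its bound does not depend on $j$.

\begin{lem}\label{lem-uniform}
For every integer $j\geq1$ and every prime divisor $E$ over $X$, there is a non-zero $g\in R_{n+2-j,\,2j+(n+1)m}$ with
$$\nu_E(g)\leq(2\lambda+1)a(E).$$
\end{lem}

\begin{proof}
The divisor $A=2L-(K_X+B)$ is ample. Choose $r>0$ such that $rA$ is Cartier and base point free. Then $H^0(X,rA)\subset R_{-r,2r}$ contains an element $f_0$ with $\nu_E(f_0)=0$. For every large integer $t$, the space $R_{-t,2t}\supset H^0(X,tA)$ is non-zero. Fix one non-zero element for each class of $t$ modulo $r$, and multiply these by powers of $f_0$. We obtain, for all large $t$, non-zero elements of $R_{-t,2t}$ on which $\nu_E$ takes only finitely many values. As $a(E)>0$, for large $q=p^e$ there is therefore a non-zero $f\in R_{-qj,2qj}$ with $\nu_E(f)\leq q\,a(E)$.

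Write $f=\sum_ag_a^qx^a$, where $a$ runs through $\{0,\dots,q-1\}^n$. Consider the form
$$\theta_a=s_0^{q(n+1)}f\,x^{(q-1)\mathbf 1-a}\,dx
=f\cdot s_0^{\,q-1+\sum a_i}\cdot\prod_{i=1}^ns_i^{\,q-1-a_i}\cdot w\omega .$$
The monomial in the $s_i$ has degree $(n+1)(q-1)$. So by Lemma \ref{lem-jac}, $\theta_a$ is a section of $K_X+qD$, where
$$D=j(2L-K_X)+(n+1)(K_X+mL).$$
By \eqref{eq-coeff} we have $\Tr^e(\theta_a)=g_aw\omega$. Proposition \ref{cartier}(2) now gives
$$g_aw\in H^0(X,K_X+D)=R_{n+2-j,\,2j+(n+1)m}\quad\text{for all }a.$$

Some non-zero term in the expansion of $f$ satisfies $\ord_E(g_a^qx^a)\leq\ord_Ef$. Moreover $-\ord_Ex_i=\nu_E(s_0)-\nu_E(s_i)\leq\nu_E(s_0)$, and $0\leq a_i<q$. For this $a$ we obtain
$$\nu_E(g_aw)\leq\frac{\nu_E(f)}q+n\,\nu_E(s_0)+\nu_E(w)\leq(2\lambda+1)a(E).\qedhere$$
\end{proof}

Bertini's theorem is not available for the resulting linear system. Instead we average over a bounded number of its members.

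\begin{proof}[Proof of Theorem \ref{thm-comp}(2)]
Fix an integer $b\geq4(2\lambda+1)$. Put $j=b+n+2$, $l=2j+(n+1)m$ and $V=R_{-b,l}$. By Lemma \ref{lem-uniform}, for each $E$ the set
$$V_E=\{0\}\cup\{g\in V\setminus\{0\}:\nu_E(g)>\tfrac b4a(E)\}$$
is a proper subspace of $V$. Multiplication by $s_0^b$ embeds $V$ in $R_{0,l+bm}$. So by Lemma \ref{lem-order} there is a bound $\dim V\leq d_0$ depending only on $n,\alpha,v$, and every non-zero $g\in V$ satisfies
$$\nu_E(g)\leq\nu_E(gs_0^b)\leq\lambda'a(E),\qquad\text{where }\lambda'=(l+bm)/\alpha .$$

Fix an integer $u\geq d_0+4d_0\lambda'/b$. As $k$ is infinite, we can choose $g_1,\dots,g_u\in V$ so that any $\dim V$ of them form a basis. Each $V_E$ contains fewer than $d_0$ of them. Put $N=ub$, $c=ul$ and $g=g_1\cdots g_u\in R_{-N,c}$. Then for every $E$,
$$\nu_E(g)\leq\tfrac{ub}4a(E)+d_0\lambda'a(E)\leq\tfrac N2a(E).$$
Define
$$\Delta=\tfrac1N(\dv g-NK_X+cL)\geq0 .$$
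Then $N\Delta$ is integral and $N(K_X+\Delta)=\dv g+cL$. Finally
$$a(E,X,\Delta)=a(E)-\tfrac1N\nu_E(g)\geq\tfrac12a(E).$$
By Lemma \ref{lem-jac}, any integer $\ell\geq2(1+\lambda)$ has the required property.
\end{proof}

We keep the notation $g,\Delta,N,c,\ell$. The sections $gs_0^{N-1}s_i$ lie in $R_{0,c+Nm}$, and $x_1,\dots,x_n$ are algebraically independent. Hence
\begin{equation}\label{eq-growth}
h^0\big(X,j(c+Nm)L\big)\geq\binom{j+n}n\quad\text{for all }j\geq0 .
\end{equation}

\section{Birational models}\label{sec-models}

\subsection{A hypersurface model}\label{sub-hyp}

The sections $s_0,\dots,s_{n+1}$ define a birational map from $X$ to a hypersurface $Z\subset\PP^{n+1}$. The next proposition does not use resolution.

\begin{prop}\label{prop-hyp}
The degree of $Z$ is bounded. There is a hypersurface $Z'\not\supset Z$ of bounded degree with the following property. Every prime divisor of $Z$ which is not contained in $Z'\cup\Sing Z$ is the birational transform of a prime divisor of $X$ which is not a component of $\Delta$.
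\end{prop}

\begin{proof}\

\textbf{Step 1}: Intersection numbers.

Let $Y$ be the normalised graph of $X\bir Z$, with morphisms $\pi:Y\to X$ and $\psi:Y\to Z$. Summing over the prime divisors $E$ of $Y$, put
$$H=-\sum_E\big(\min_i\ord_Es_i\big)E,\qquad \Phi=\sum_E\big(\min_i\nu_E(s_i)\big)E .$$
Then $\OO_Y(H)\cong\psi^*\OO_Z(1)$, $\Phi\geq0$ and $H+\Phi=\pi^*(K_X+B+mL)$. So
$$(m+1)\pi^*L-H=\Phi+\pi^*(L-K_X-B)$$
is the sum of an effective divisor and a nef divisor. Intersecting it with products of $H$ and $\pi^*L$, we find that
$$H^n+\Phi\cdot H^{n-1}\leq(m+1)\,\pi^*L\cdot H^{n-1}\leq(m+1)^nL^n .$$
By Lemma \ref{lem-order}(2) all of these numbers are bounded. In particular $\deg Z=H^n$ is bounded.

Let $P\not\subset\Sing Z$ be a prime divisor of $Z$. Then $\psi$ is an isomorphism over the generic point of $P$. If $E$ is the birational transform of $P$ on $Y$, then $\deg P=E\cdot H^{n-1}$.

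\textbf{Step 2}: If $E$ is $\pi$-exceptional, its coefficient in $\Phi$ is at least $a(E)/n$.

Choose $s\in\{s_0,\dots,s_{n+1}\}$ with $\nu_E(s)$ minimal. Then $H_0=H+\dv s$ is the pullback of a hyperplane which does not contain $P$. The complement of this hyperplane in $Z$ is affine. Over it the coherent sheaf $\psi_*\OO_Y(K_Y+E)$ has a section $\theta_0$ which generates it at the generic point of $P$. So $\theta_0$ has non-zero residue along $E$, and is a section of $K_Y+E+qH_0$ for large $q=p^e$.

Among the functions $s_i/s$, choose $y_1,\dots,y_{n-1}$ which restrict to a separating transcendence basis of $k(E)$. By \eqref{eq-coeff} on $E$ and Proposition \ref{cartier}(3), there is $a\in\{0,\dots,q-1\}^{n-1}$ such that $\theta=\Tr^e(y^a\theta_0)$ has non-zero residue along $E$. Since $y^a\theta_0$ is a section of $K_Y+E+qnH_0$, the form $\theta$ is a section of $K_Y+E+nH_0$.

Write $\theta=h\omega$, so that $\ord_Eh=-1-\ord_E\omega$. As $E$ is $\pi$-exceptional and $\pi_*H\leq K_X+mL$, we have $hs^n\in R_{n+1,nm}$. By Lemma \ref{lem-order}(1),
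$$0\leq\nu_E(hs^n)=-a(E)+n\,\nu_E(s),$$
as claimed.

\textbf{Step 3}: Construction of $Z'$.

By Step 2 and Lemma \ref{lem-jac}, the divisors $P$ for which $E$ is $\pi$-exceptional have total degree at most $n(1+\lambda)\,\Phi\cdot H^{n-1}$. Each component of $\Delta$ has coefficient at least $1$ in the effective divisor
$$N\Delta+N(\dv s_0+K_X+mL)\sim(c+Nm)L .$$
So the divisors $P$ which come from components of $\Delta$ have total degree at most $(c+Nm)\,\pi^*L\cdot H^{n-1}$. Both numbers are bounded by Step 1. A subvariety of degree $d$ is cut out, as a set, by forms of degree $d$. Hence all of these $P$ lie on a hypersurface $Z'\not\supset Z$ of bounded degree.
\end{proof}

\subsection{Log smooth models}

\begin{prop}\label{prop-models}
There are finitely many log smooth projective families $(\cW,\Gamma)\to T$, with $T$ integral and of finite type over $\Z$ and $\Gamma$ a $\Q$-divisor with coefficients in $[0,1)$, with the following property. The morphism $\cW\to T$ and the components of $\Gamma$ have geometrically irreducible fibres. If $(X,B,L)\in\cP(n,\alpha,v)$ and $(\mathrm R_n)$ holds in its characteristic, then there are a geometric fibre $(W,\Gamma_W)$ of one of these families and a birational contraction $W\bir X$ such that:
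\begin{enumerate}
\item The divisor $\Theta=\sum_{P\subset W}\max\{0,1-a(P,X,\Delta)\}\,P$ has pairwise disjoint components, and $\Theta\leq\Gamma_W$.
\item For all $j\geq0$,
$$H^0(X,j(K_X+\Delta))=H^0(W,j(K_W+\Theta))=H^0(W,j(K_W+\Gamma_W)).$$
\end{enumerate}
\end{prop}

\begin{proof}
The pairs of hypersurfaces $(Z,Z')$ from Proposition \ref{prop-hyp} correspond to geometric points of a scheme $T$ of finite type over $\Z$. Apply Remark \ref{rem-noeth} to them. By constructibility $Z_\eta$ is integral and is not contained in $Z'_\eta$. Statement $(\mathrm R_n)$ holds over $\eta$, and we spread out the resolution which it provides. So we may assume that each $Z$ is dominated by a fibre $(W_0,\Sigma_0)$ of one log smooth family, in such a way that $W_0\setminus\Sigma_0\to Z\setminus Z'$ is an open immersion. Put
$$(W,\Sigma)=(W_0^{(\ell+1)},\Sigma_0^{(\ell+1)}).$$
This is again a fibre of one log smooth family. We may assume that the total space and the boundary components of this family have geometrically irreducible fibres.

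By Proposition \ref{prop-hyp}, a prime divisor $P\not\subset\Sigma_0$ of $W_0$ is a divisor on $X$ with $a(P,X,\Delta)=1$. As $(X,\Delta)$ is $\frac1\ell$-lc,
$$\Delta_0:=\sum_{P\subset W_0}\big(1-a(P,X,\Delta)\big)P\leq(1-\tfrac1\ell)\Sigma_0 .$$
Let $\pi:Y\to X$ and $\mu:Y\to W_0$ be birational morphisms from a normal projective variety, compatible with $W_0\bir X$. The divisor $\pi^*(K_X+\Delta)$ is nef and pushes forward to $K_{W_0}+\Delta_0$. By the negativity lemma \cite[2.3]{Bir16} it is at most $\mu^*(K_{W_0}+\Delta_0)$. So for every $E$,
$$a(E,W_0,(1-\tfrac1\ell)\Sigma_0)\leq a(E,X,\Delta).$$
By Lemma \ref{lem-bary}, every $E$ with $a(E,X,\Delta)\leq1$ is a divisor on $W_0^{(\ell)}$. This includes all prime divisors of $X$, so $W\bir X$ is a birational contraction. It also includes the components of $\Theta$. They are components of $\Sigma_0^{(\ell)}$, so they are disjoint on $W$.

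Let $\Gamma_W$ be the birational transform of $\Delta$ plus $1-\frac1\ell$ times the sum of the divisors contracted by $W\bir X$. Then $\Theta\leq\Gamma_W$, and $\Gamma_W$ is supported on $\Sigma$. Its coefficients lie in the finite set $\{1-\frac1\ell\}\cup([0,1)\cap\frac1N\Z)$. So $\Gamma_W$ is the restriction of one of finitely many divisors $\Gamma$ on the family.

For (2), the first space is contained in the second because an effective $\Q$-Cartier divisor on $X$ has effective pullback. The second is contained in the third by (1). The third is contained in the first because $W\bir X$ is a birational contraction and $\Gamma_W$ pushes forward to $\Delta$.
\end{proof}

\section{Extension}\label{sec-ext}

We begin with a statement on a single fibre. What matters is that the divisor $A$ does not depend on $G$.

\begin{lem}\label{lem-surj}
Let $S$ be a smooth projective variety and $\Theta$ a smooth reduced divisor on $S$, possibly zero. There is an ample divisor $A'$ with the following property. Suppose that $A$ is a divisor with $A-A'$ nef, and that $G\geq0$ is a divisor containing no component of $\Theta$. Then
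$$\Tr^e:H^0(S,K_S+\Theta+p^eA-G)\to H^0(S,K_S+\Theta+A)$$
is surjective for all large $e$.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the kernel of the surjection $\Tr:F_*\OO_S(K_S+\Theta)\to\OO_S(K_S+\Theta)$. By Fujita's vanishing theorem \cite{Fuj} there is an ample $A'$ such that $H^1(S,\mathcal K\otimes\OO_S(A'+P))=0$ for every nef divisor $P$. So for $A$ as in the statement,
\begin{equation}\label{eq-onestep}
\Tr:H^0(S,K_S+\Theta+p^{i+1}A)\to H^0(S,K_S+\Theta+p^iA)
\end{equation}
is surjective for all $i\geq0$.

We claim that $\Tr^{e_0}:F^{e_0}_*\OO_S(K_S+\Theta-G)\to\OO_S(K_S+\Theta)$ is surjective for some $e_0$. Surjectivity is an open condition, and it persists when $e_0$ increases, so it is enough to find $e_0$ at each closed point. Choose local coordinates $z$ in which $\Theta$ is empty or equal to $\{z_1=0\}$. Let $z^u$ be the product of those coordinates which do not define $\Theta$, so that $z^u\frac{dz}z$ generates $\OO_S(K_S+\Theta)$. The power series of a local equation $f$ of $G$ contains a monomial $z^a$ which involves only these coordinates. Take $q=p^{e_0}>\sum a_i$ and write $f=\sum_bf_b^qz^b$, with $0\leq b_i<q$. Then $f_a$ is a unit. The form $fz^{qu-a}\frac{dz}z$ is a local section of $K_S+\Theta-G$, and its trace is the generator $f_az^u\frac{dz}z$. This proves the claim.

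By Serre vanishing,
$$\Tr^{e_0}:H^0(S,K_S+\Theta+p^eA-G)\to H^0(S,K_S+\Theta+p^{e-e_0}A)$$
is surjective for large $e$. Now compose with the maps \eqref{eq-onestep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ext}]\

\textbf{Step 1}: Choice of $A$.

We omit restrictions to $S$ from the notation, and identify $(K_{\cW}+S)|_S$ with $K_S$ by the residue. Write $r\Theta=\Theta_0+\dots+\Theta_{r-1}$ with each $\Theta_j$ reduced, possibly zero. For a divisor $A$ put
$$A_0=A,\qquad A_{j+1}=K_{\cW}+S+\Theta_j+A_j\quad(0\leq j<r),$$
so that $A_r=rD+A$. Choose $A$ so ample that $H^0(\cW,A)\to H^0(S,A)$ is surjective and that, for $0\leq j<r$, the divisor $A_j|_S$ is very ample and satisfies the hypothesis of Lemma \ref{lem-surj} for $(S,\Theta_j|_S)$.

Call a non-zero section $\sigma\in H^0(S,lrD)$ \emph{admissible} if it does not vanish identically on any component of $\Theta|_S$. We will prove:
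\begin{itemize}
\item[$(*)$] Let $\sigma$ be admissible and $0\leq j<r$. If all elements of $\sigma\cdot H^0(S,A_j)$ extend to $\cW$, then so do all elements of $\sigma\cdot H^0(S,A_{j+1})$.
\end{itemize}
This implies the theorem. Indeed, if $\sigma'\in V$ is admissible then so is $\sigma\sigma'$, and $\sigma\cdot H^0(S,A_r)$ contains $\sigma\sigma'\cdot H^0(S,A_0)$. Starting from $\sigma=1$, we find by induction that all elements of $\sigma_1\cdots\sigma_l\cdot H^0(S,A)$ extend, for any admissible $\sigma_1,\dots,\sigma_l\in V$. By the hypothesis on the base locus, the admissible elements span $V$.

\textbf{Step 2}: An auxiliary section.

In the situation of $(*)$ put $M=lrD+A_j$. Let $\Lambda\subset H^0(\cW,M)$ be a finite-dimensional space which restricts onto $\sigma\cdot H^0(S,A_j)$. Choose a non-empty finite set $Q\subset S$ of closed points at which $\sigma$ does not vanish, containing a point of each component of $\Theta|_S$. We claim that for some $b>0$ there is a section
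$$\gamma\in H^0(\cW,K_{\cW}+S+\Theta_j+bM)$$
which vanishes at no point of $Q$.

Let $\mu:Y\to\cW$ be the normalised graph of the map $\cW\bir\PP(\Lambda)\times C$, and let $\psi:Y\to Y'$ be the Stein factorisation of $Y\to\PP(\Lambda)\times C$. Then $\mu^*M\sim\psi^*H+\Phi$, where $H$ is ample and $\Phi\geq0$ is the fixed part. The system $\Lambda$ has no base points on $Q$. So $\mu$ is an isomorphism near $Q$, and $\Phi$ is disjoint from $Q$. As $A_j|_S$ is very ample, each point of $Q$ is isolated in its fibre over $\PP(\Lambda)\times C$. By Zariski's main theorem, $\psi$ is an isomorphism over a neighbourhood of $\psi(Q)$. For large $b$ the sheaf
$$\psi_*\mu^*\OO_{\cW}(K_{\cW}+S+\Theta_j)\otimes\OO_{Y'}(bH)$$
is globally generated. A general section of it, multiplied by the equation of $b\Phi$, gives $\gamma$.

\textbf{Step 3}: Proof of $(*)$.

The quotient $\gamma'=\gamma|_S/\sigma^b$ is a non-zero rational section of $K_S+\Theta_j+bA_j$. Its divisor of zeros $G$ does not meet $Q$, so it contains no component of $\Theta_j|_S$. Take $q=p^e>b$ so large that the conclusion of Lemma \ref{lem-surj} holds for this $G$, and that $H^0(S,(q-b)A_j)$ is spanned by products of $q-b$ sections of $A_j$.

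Let $\theta\in H^0(S,A_{j+1})=H^0(S,K_S+\Theta_j+A_j)$. Then $\theta=\Tr^e(\theta')$ for some $\theta'\in H^0(S,K_S+\Theta_j+qA_j-G)$. The quotient $h'=\theta'/\gamma'$ is a regular section of $(q-b)A_j$. So there is $h\in H^0(\cW,(q-b)M)$, a polynomial in the elements of $\Lambda$, with $h|_S=\sigma^{q-b}h'$. Now $\gamma h$ is a section of $K_{\cW}+S+\Theta_j+qM$ whose restriction to $S$ is $\sigma^q\theta'$. By Proposition \ref{cartier},
$$\Tr^e(\gamma h)\in H^0(\cW,K_{\cW}+S+\Theta_j+M)=H^0(\cW,lrD+A_{j+1})$$
restricts to $\Tr^e(\sigma^q\theta')=\sigma\theta$. This proves $(*)$.
\end{proof}

\section{Boundedness}\label{sec-bdd}

It is enough to treat each family $(\cW,\Gamma)\to T$ of Proposition \ref{prop-models} separately. Let $\cT$ be the collection of geometric points $t$ of $T$ which arise from the triples under consideration. By Remark \ref{rem-noeth} we may assume that $\cT$ is dense in $T$, and we are free to shrink $T$. Write $(W_t,\Gamma_t)$ for the fibres. If $t$ arises from $(X,B,L)$, then Proposition \ref{prop-models}(2) gives
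\begin{equation}\label{eq-vol}
\vol(K_{W_t}+\Gamma_t)=(K_X+\Delta)^n=(c/N)^nL^n .
\end{equation}

\begin{lem}\label{lem-generic}
Suppose that $(\mathrm M_n)$ holds over $\eta$. After shrinking $T$, there is an integer $M>0$ such that $ML$ is a very ample Cartier divisor for all triples giving points of $\cT$. Moreover $L^n$ is the same for all of them.
\end{lem}

\begin{proof}
We first show that $K_{W_\eta}+\Gamma_\eta$ is big. Let $r_0$ be a positive multiple of $N(c+Nm)$ such that $r_0\Gamma$ is integral. For each fixed $j$, the number $h^0(W_t,jr_0(K_{W_t}+\Gamma_t))$ is constant for $t$ over a dense open subset of $T$, which contains points of $\cT$. So by Proposition \ref{prop-models}(2) and \eqref{eq-growth}, its value at $\eta$ is at least $\binom{j+n}n$. As $j$ is arbitrary, $K_{W_\eta}+\Gamma_\eta$ is big.

By $(\mathrm M_n)$ the pair $(W_\eta,\Gamma_\eta)$ has a log canonical model $X'_\eta$. Thus there are birational morphisms $\mu_\eta:Y_\eta\to W_\eta$ and $\phi_\eta:Y_\eta\to X'_\eta$ of normal projective varieties, and a positive multiple $r$ of $r_0$, such that
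$$r\mu_\eta^*(K_{W_\eta}+\Gamma_\eta)=\phi_\eta^*A_\eta+E_\eta .$$
Here $A_\eta$ is very ample, and $E_\eta$ is an effective Cartier divisor whose image in $X'_\eta$ has codimension at least $2$. By Remark \ref{rem-noeth} we may assume that these data spread out with the same properties on every geometric fibre, and that $A_t^n$ is constant. If $t$ arises from $(X,B,L)$, we obtain an isomorphism of graded rings
$$\bigoplus_{j\geq0}H^0(X,jr(K_X+\Delta))=\bigoplus_{j\geq0}H^0(W_t,jr(K_{W_t}+\Gamma_t))\cong\bigoplus_{j\geq0}H^0(X'_t,jA_t),$$
induced by the birational map $X\bir X'_t$. Both $K_X+\Delta$ and $A_t$ are ample. So this map is an isomorphism, under which $r(K_X+\Delta)\sim A_t$. We may take $M=rc/N$, and then $L^n=A_t^n/M^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bdd}]
The characteristic of $\eta$ is either zero or that of the points of $\cT$. In both cases $(\mathrm M_n)$ holds over $\eta$, so Lemma \ref{lem-generic} applies. Noetherian induction produces finitely many integers $M$, and we take their product. By Lemma \ref{lem-order}(2), the system $|ML|$ embeds $X$ with bounded degree in a projective space of bounded dimension. Such subvarieties are bounded over $\Z$ by \cite[Corollaire 6.11]{Kle}.
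\end{proof}

Without $(\mathrm M_n)$ we compare the fibres by means of Theorem \ref{thm-ext}.

\begin{proof}[Proof of Theorem \ref{thm-vol}]
The statement about birational contractions is part of Proposition \ref{prop-models}. For the volumes, if $\eta$ has characteristic zero we apply Lemma \ref{lem-generic}. So suppose that it has characteristic $p>0$. By \eqref{eq-vol} it is enough to show that
$$\vol(K_{W_t}+\Gamma_t)=\vol(K_{W_\eta}+\Gamma_\eta)\quad\text{for all }t\in\cT .$$
The inequality $\geq$ follows from semicontinuity. For the converse we may assume that $t$ does not lie over the generic point of $T$. Let $(X,B,L)$ be the corresponding triple, defined over $k$.

Volumes do not change when the ground field is enlarged. So we may assume that an irreducible component of $T\otimes k$ through $t$ contains a $k$-point lying over the generic point of $T$. Join this point to $t$ by an irreducible curve. Let $C$ be an affine open subset of its normalisation, containing a point above $t$. The generic point of $C$ maps to that of $T$. Pull the family back to $C$, and put $S=W_t$.

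Let $\Theta$ be the divisor on $S$ given by Proposition \ref{prop-models}(1). It extends to a divisor $\Theta\leq\Gamma$ on the family over $C$. The components of the extension are disjoint, because their intersections are smooth and proper over $C$ and do not meet $S$. Choose $r>0$ such that $r\Theta$ is integral and $r(K_X+\Delta)$ is a very ample Cartier divisor. Put
$$V=H^0(S,r(K_S+\Theta))=H^0(X,r(K_X+\Delta)).$$
A component $P$ of $\Theta|_S$ has coefficient $1-a(P,X,\Delta)$. So a section of $r(K_X+\Delta)$ which does not vanish at the centre of $P$ on $X$ gives a section of $r(K_S+\Theta)$ which does not vanish along $P$. Hence Theorem \ref{thm-ext} applies.

The image of the restriction map in Theorem \ref{thm-ext} has the same dimension as the space of sections on the generic fibre. So for large $l$,
$$h^0\big(W_\eta,lr(K_{W_\eta}+\Theta_\eta)+A_\eta\big)\geq\dim V^l=h^0(X,lr(K_X+\Delta)),$$
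where $\eta$ now denotes a geometric generic point of $C$. Removing $A_\eta$ changes the left hand side by $O(l^{n-1})$. Therefore
$$\vol(K_{W_\eta}+\Gamma_\eta)\geq\vol(K_{W_\eta}+\Theta_\eta)\geq(K_X+\Delta)^n=\vol(K_{W_t}+\Gamma_t).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-K}]
We recall the estimate of Fujita and Odaka \cite{FO}. Put $H=-(K_X+B)$ and let $0\leq D\sim_\Q H$. Let $E$ be a prime divisor on $\pi:Y\to X$ with $\tau=D(E)>0$. For $0\leq t\leq\tau$ the divisor $\frac t\tau\pi^*D-tE$ is effective, so
$$\vol(\pi^*H-tE)\geq(1-t/\tau)^nH^n .$$
Definition \ref{def-K} gives $a(E,X,B)\geq\tau/(n+1)$. Hence $(X,B+\frac1{n+1}D)$ is log canonical, and
$$(X,B,rH)\in\cP\big(n,\tfrac1{r(n+1)},r^nv\big).$$
Parts (2) and (3) now follow from Theorems \ref{thm-vol} and \ref{thm-bdd}.

For (1), apply Theorem \ref{thm-comp} with $L=-K_X$. Then $|-(m-1)K_X|$ is birational and $G=N\Delta\in|-(N+c)K_X|$. As $\frac1{N+c}G\leq\Delta$, the pair $(X,\frac1{N+c}G)$ is klt.
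\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-3}]
Statement $(\mathrm R_3)$ holds for all $p$, and $(\mathrm M_3)$ holds for $p\geq5$. So this is Corollary \ref{cor-K} with $n=3$ and $B=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bir16} C.~Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{BW} C.~Birkar and J.~Waldron, \emph{Existence of Mori fibre spaces for 3-folds in char $p$}, Adv. Math. \textbf{313} (2017).

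\bibitem{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra \textbf{320} (2008) and \textbf{321} (2009).

\bibitem{Cut} S.~D. Cutkosky, \emph{Resolution of singularities for 3-folds in positive characteristic}, Amer. J. Math. \textbf{131} (2009).

\bibitem{FO} K.~Fujita and Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem{Fuj} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016, Springer, 1983.

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES \textbf{28} (1966) and \textbf{32} (1967).

\bibitem{HM} C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type II}, J. Amer. Math. Soc. \textbf{23} (2010).

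\bibitem{HMX13} C.~Hacon, J.~McKernan and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013).

\bibitem{HMX14} C.~Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014).

\bibitem{HW} C.~Hacon and J.~Witaszek, \emph{The minimal model program for threefolds in characteristic 5}, Duke Math. J. \textbf{171} (2022).

\bibitem{HX} C.~Hacon and C.~Xu, \emph{On the three dimensional minimal model program in positive characteristic}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{Hir} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. \textbf{79} (1964).

\bibitem{HH} M.~Hochster and C.~Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. \textbf{147} (2002).

\bibitem{Jia} C.~Jiang, \emph{Boundedness of $\Q$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

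\bibitem{XJ} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem{KK} K.~Kaveh and A.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012).

\bibitem{Kle} S.~Kleiman, \emph{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, Expos\'e XIII, Lecture Notes in Math. 225, Springer, 1971.

\bibitem{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem{Kol23} J.~Koll\'ar, \emph{Families of stable 3-folds in positive characteristic}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023).

\bibitem{LM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem{Mus} M.~Musta\c t\u a, \emph{The non-nef locus in positive characteristic}, Clay Math. Proc. \textbf{18} (2013).

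\bibitem{MS} M.~Musta\c t\u a and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014).

\bibitem{OAI} OpenAI, \emph{Bounded klt complements for Fano contractions}, preprint, 2026, github.com/openai/math.

\bibitem{Pau} M.~P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. \textbf{76} (2007).

\bibitem{JS} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem{Sch} K.~Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. \textbf{696} (2014).

\bibitem{Siu} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998).

\bibit{Tan} H.~Tanaka, \emph{The trace map of Frobenius and extending sections for threefolds}, Michigan Math. J. \textbf{64} (2015).

\bibitem{Wal} J.~Waldron, \emph{The LMMP for log canonical 3-folds in characteristic $p>5$}, Nagoya Math. J. \textbf{230} (2018).

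\end{thebibliography}

\end{document}
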